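\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\oF}{\overline F}

\begin{document}

\title[Nuclear dimension of algebraic groups]{On the nuclear dimension of algebraic groups and algebraic actions over local fields}
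\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the full $C^*$-algebra of every linear algebraic group over a $p$-adic field has finite nuclear dimension. More generally, this holds for the crossed product attached to any algebraic action over any local field of characteristic zero. We also show that the unitary dual of a connected $p$-adic algebraic group has topological dimension equal to the split rank of the group.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{The question}

Let $F$ be a local field of characteristic $0$, and let a linear algebraic group $G$ over $F$ act on a variety $X$. Does the full crossed product
$$C_0(X(F))\rtimes G(F)$$
have finite nuclear dimension?

We prove that it always does. The group may be disconnected and non-reductive, $G(F)$ may be non-amenable, and the stabilizers are arbitrary. The main work is in the case where $X$ is a point, that is, the case of the group $C^*$-algebra $C^*(G(F))$.

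\sssec{}
Nuclear dimension, introduced by Winter and Zacharias \cite{WZ}, extends covering dimension to $C^*$-algebras. Its finiteness is a basic regularity property, and it is a standing problem to decide which group algebras and crossed products have it.

The group $G(F)$ is known to be of type I \cite{BE}. This does not answer the question. It provides a composition series which may be transfinite, while the general estimate for the nuclear dimension of an extension loses something at each step. One therefore needs a bound on the number of steps, and this bound has to be uniform over the infinitely many groups that appear as iterated stabilizers.

\sssec{Earlier work}
Among discrete groups, finiteness is known for finitely generated nilpotent groups \cite{EM} and for virtually polycyclic groups \cite{EW}. Belti\c t\u a and Belti\c t\u a proved it for simply connected nilpotent Lie groups \cite[Sect.~6]{BB1}, and constructed finite composition series for completely solvable Lie groups \cite{BB2}.

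Hirshberg and Wu \cite{HW} treated all actions of $\mathbb Z$ on finite-dimensional spaces. For actions with uniformly compact orbits, they also bounded the nuclear dimension of the crossed product in terms of the orbit space and the stabilizers. Enstad, Favre and Raum \cite{EFR} treated free actions of Lie groups of polynomial growth. The recent theorem of \cite{OA} concerns algebras without elementary subquotients, and so does not apply to algebras of type I.

We know of no earlier result that covers general $p$-adic algebraic groups, or general algebraic actions.

\ssec{Results on group $C^*$-algebras}

A \emph{finite cover} of $G(F)$ is a topological central extension of $G(F)$ by a finite abelian group. Our main result is the following (see Theorem~\ref{t:main}).

\begin{thm}\label{i:main}
Let $G\subset \GL_n$ be an algebraic group over $F$, cut out by polynomials of degree $\le\delta$ in the matrix entries. For every finite cover $\Gamma$ of $G(F)$, the nuclear dimension of $C^*(\Gamma)$ is bounded by a constant that depends only on $n$ and $\delta$.
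\end{thm}

The constant does not depend on $F$. Thus for a group over a number field, one bound serves at all places.

\sssec{}
Over a $p$-adic field we compute the dimension of the unitary dual exactly. Let $\rk(G)$ be the largest dimension of an $F$-split torus in $G$. The \emph{topological dimension} of a $C^*$-algebra is the supremum of the covering dimensions of the compact Hausdorff subspaces of its primitive spectrum.

\begin{thm}\label{i:rank}
Let $F$ be non-archimedean and $G$ connected. Then $C^*(G(F))$ has topological dimension $\rk(G)$. Its nuclear dimension is at least $\rk(G)$, with equality if $G$ is reductive.
\end{thm}

\ssec{Results on crossed products}

\begin{thm}\label{i:actions}
For any action of $G$ on a variety $X$, the algebra $C_0(X(F))\rtimes G(F)$ has finite nuclear dimension. If $F$ is non-archimedean, its topological dimension is at most $\max_{x\in X(F)}\rk(G_x)$.
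\end{thm}

The finiteness assertions pass to reduced group algebras and reduced crossed products, as these are quotients of the full ones.

\sssec{}
We do not determine the exact nuclear dimension for non-reductive groups, and our constants are large. The proof uses the orbit method and Levi decompositions, so it does not cover fields of positive characteristic.

\ssec{Contents of the paper}

\sssec{}
Sect.~\ref{s:rec} collects the facts about $C^*$-algebras that we need.

\sssec{}
In Sect.~\ref{s:strat} we cut an algebraic action into finitely many strata. On each stratum the geometric orbits are the fibers of a continuous map to a product of Grassmannians. This is a variant of Rosenlicht's theorem on generic quotients, arranged so that the number of strata is controlled by degrees.

We then reduce the dimension of a crossed product to the case of a single orbit. Drinfeld and Gaitsgory \cite[Sect.~2]{DG} use a d\'evissage of the same kind to bound the cohomological dimension of algebraic stacks.

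\sssec{}
In Sect.~\ref{s:red} we treat finite covers of reductive groups, using central characters.

\sssec{}
In Sect.~\ref{s:proof} we prove Theorem~\ref{i:main}. The induction through the unipotent radical and metaplectic covers is Duflo's \cite{Du}. It was used by Chabert, Echterhoff and Nest \cite{CEN} for the Connes--Kasparov conjecture, and by Bekka and Echterhoff \cite{BE} for the type I property. What we add is that the induction stays within one class of groups of bounded degree, so that each step costs a bounded factor.

\sssec{}
In Sect.~\ref{s:cons} we deduce Theorems~\ref{i:rank} and~\ref{i:actions}, and a stability theorem.

\ssec{Conventions, notation and terminology}

A variety is a separated reduced scheme of finite type over $F$. Algebraic groups are affine and need not be connected. Such a group $L$ is \emph{reductive} if its identity component $L^0$ is. We fix an algebraic closure $\oF$.

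Locally compact groups are second countable, $C^*$-algebras are separable, and crossed products are full. We write $\CK$ for the compact operators on a separable Hilbert space, possibly finite-dimensional. We put
$$\nu(A):=\dn(A)+1,$$
and we write $\tau(A)$ for the topological dimension of $A$.

\section{Recollections: dimensions of $C^*$-algebras}\label{s:rec}

\ssec{Nuclear dimension}

\sssec{}
By definition, $\dn(A)\le m$ if the identity of $A$ is a point-norm limit of compositions
$$A\to E_0\oplus\dots\oplus E_m\to A$$
of the following kind. The $E_i$ are finite-dimensional, the first map is a completely positive contraction, and the second map is a completely positive contraction of order zero on each $E_i$.

\sssec{}\label{sss:nuc}
We use the following properties, from \cite[Sect.~2]{WZ}.

\begin{enumerate}
\item[(N1)] $\nu$ is Morita invariant. It does not increase on passing to a quotient or to a hereditary subalgebra.
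\item[(N2)] If $A$ is a finite direct sum, or the closure of an increasing union, of algebras $A_i$, then $\nu(A)\le\sup_i\nu(A_i)$.
\item[(N3)] $\nu(A)\le\nu(J)+\nu(A/J)$ for every ideal $J\subset A$.
\item[(N4)] $\dn(\CK)=0$, and $\dn(C(Y))=\dim Y$ for $Y$ compact metrizable.
\end{enumerate}

\sssec{}
Let $Y$ be a second countable locally compact Hausdorff space. By the Dauns--Hofmann theorem, a $C_0(Y)$-algebra structure on $A$ is the same as a continuous map $\Prim A\to Y$. The fiber $A_y$ is the quotient of $A$ whose primitive spectrum is the preimage of $y$. By \cite[Lemma~3.3]{HW}, which goes back to Carri\'on \cite[Lemma~3.1]{Ca},
\begin{equation}\label{e:bundle}
\nu(A)\le(\dim Y+1)\cdot\sup_{y\in Y}\nu(A_y).
\end{equation}

\ssec{Topological dimension}

It is clear that $\tau$ is Morita invariant and does not increase on passing to a quotient.

\begin{lem}\label{l:tau}
{\em(a)} For an ideal $J\subset A$, one has $\tau(A)=\max(\tau(J),\tau(A/J))$.

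{\em(b)} For a $C_0(Y)$-algebra $A$, one has $\tau(A)\le\dim Y+\sup_y\tau(A_y)$.
\end{lem}

\begin{proof}
Let $C\subset\Prim A$ be compact Hausdorff. It is second countable, hence metrizable.

In (a), the set $C\cap\Prim(A/J)$ is compact, and its complement in $C$ is a countable union of compact subsets of $\Prim J$. The countable closed sum theorem gives the inequality $\le$. The opposite inequality is obvious.

In (b), the map $C\to Y$ is closed, so Hurewicz's theorem bounds $\dim C$ by $\dim Y$ plus the largest dimension of a fiber. For both theorems see \cite[Ch.~1]{En}.
\end{proof}

\ssec{Crossed products}

Let a locally compact group $\Lambda$ act on a $C^*$-algebra $B$. For a $\Lambda$-stable locally closed subset $S\subset\Prim B$, let $B_S$ be the corresponding subquotient, and put $A_S:=B_S\rtimes\Lambda$.

\begin{enumerate}
\item[(C1)] If $S'\subset S$ is open and $\Lambda$-stable, the sequence
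$$0\to A_{S'}\to A_S\to A_{S\setminus S'}\to0$$
is exact \cite[Prop.~3.19]{Wi}.
\item[(C2)] If $c:S\to Y$ is a continuous $\Lambda$-invariant map to a compact metrizable space, then $A_S$ is a $C(Y)$-algebra with fibers $A_{c^{-1}(y)}$.
\item[(C3)] Let $\Lambda_1\subset\Lambda$ be a closed subgroup. Let $S\to\Lambda/\Lambda_1$ be a continuous equivariant map, with fiber $S_1$ over the base point. Then $A_S$ is Morita equivalent to $B_{S_1}\rtimes\Lambda_1$ \cite[Theorem~17]{Gr}.
\end{enumerate}

To see (C2), note that $C(Y)$ acts on $B_S$ by $\Lambda$-invariant central multipliers, and hence acts centrally on $A_S$. The functions vanishing at $y$ generate the ideal $A_{S\setminus c^{-1}(y)}$, and (C1) identifies the quotient.

\section{Stratifying an algebraic action}\label{s:strat}

Throughout this section, an algebraic group $H\subset\GL_n$ acts on a variety $X$. For $x\in X(F)$, let $O_x:=H(\oF)\cdot x$ be the geometric orbit and $H_x$ the stabilizer.

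\ssec{Test systems}

\begin{defn}
The group $H\subset\GL_n$ has \emph{complexity $\le\delta$} if $H(\oF)$ is the zero set in $\GL_n(\oF)$ of a family of polynomials of degree $\le\delta$ in the matrix entries.
\end{defn}

\begin{defn}
A \emph{test system} for the action consists of a finite cover of $X$ by affine opens $X_j$, together with finite-dimensional subspaces $E_j\subset F[X_j]$, subject to the following condition. For all $x\in X(F)$ and all $j$, the closure of $O_x\cap X_j$ in $X_j(\oF)$ is the zero set of
$$I_j(x):=\{\varphi\in E_j\otimes\oF\ :\ \varphi\text{ vanishes on }O_x\cap X_j\}.$$
The \emph{size} of the test system is $\sum_j\dim E_j$.
\end{defn}

\sssec{}\label{sss:elim}
We need a standard bound from elimination theory \cite{He}. For all $a,b,c$ there is an integer $D$, independent of the field, with the following property. If $W\subset\oF^{\,a}\times\oF^{\,b}$ is the zero set of polynomials of degree $\le c$, then the closure of its projection to $\oF^{\,b}$ is the zero set of polynomials of degree $\le D$.

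By taking products, a union of $s$ such closures is the zero set of polynomials of degree $\le sD$.

\begin{lem}\label{l:test}
{\em(a)} Every action has a test system. The stabilizers $H_x$, $x\in X(F)$, have bounded complexity.

{\em(b)} For $\delta\ge n$ there is an integer $M(n,\delta)$ with the following property. Let $H$ have complexity $\le\delta$, and let $\fu\subset\mathfrak{gl}_n(F)$ be an $\Ad(H)$-stable subspace. Then the action of $H$ on $\fu^*$ has a test system of size $\le M(n,\delta)$, and all stabilizers $H_f$, $f\in\fu^*$, have complexity $\le\delta$.
\end{lem}

\begin{proof}
(a) Choose a finite affine open cover $\{X_j\}$. Embed $H$ and each $X_j$ as closed subvarieties of affine spaces. For each $i,j$, the open set
$$\{(h,x)\in H\times X_i\ :\ hx\in X_j\}$$
is a finite union of principal open sets $\{g\ne0\}$. On each of them, the coordinates of $hx$ are polynomials $P(h,x,1/g)$.

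So for fixed $x\in X_i(F)$, the set $O_x\cap X_j$ is a union of a bounded number of projections of sets
$$\{(h,t,y)\ :\ h\in H,\ \ t\cdot g(h,x)=1,\ \ y=P(h,x,t)\}.$$
The degrees of these equations are bounded independently of $x$. By Sect.~\ref{sss:elim}, we may take for $E_j$ the restrictions of the polynomials of degree $\le D$, for some $D$.

Since $X$ is separated, the condition $hx=x$ defines a closed subset of $H\times X_i$. Choose finitely many equations for it, and multiply them by powers of $\det(h)$ so that they are polynomial in the entries of $h$. Substituting $x$ gives equations of bounded degree for $H_x$ in $H$.

\smallskip

(b) Choose a basis $v_k$ of $\fu$, and extend $f\in\fu^*$ to a linear form $\tilde f$ on $\mathfrak{gl}_n(F)$. Write $\adj(h)$ for the adjugate matrix. The orbit of $f$ is the projection to the coordinates $y_k$ of the set
$$\{(h,t,y)\ :\ h\in H,\ \ t\det(h)=1,\ \ y_k=t\cdot\tilde f(h\,v_k\adj(h))\}.$$
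These equations have degree $\le\delta+1$ and involve at most $2n^2+1$ variables. So we may take the single chart $\fu^*$, with the polynomials of degree $\le D$, where $D$ depends only on $n$ and $\delta$.

The stabilizer is defined in $H$ by the equations
$$\tilde f(h\,v_k\adj(h))=\det(h)\,f(v_k),$$
which have degree $\le n\le\delta$.
\end{proof}

\ssec{The stratification}

\begin{prop}\label{p:strat}
Suppose that the action has a test system of size $M$. Then there are closed $H(F)$-stable subsets
$$\emptyset=T_{-1}\subset T_0\subset\dots\subset T_M=X(F),$$
a compact metrizable space $Y$, and continuous $H(F)$-invariant maps
$$c_i:T_i\setminus T_{i-1}\to Y$$
with the following properties.
\begin{enumerate}
\item[(i)] $\dim Y\le2M^2$, and $\dim Y=0$ if $F$ is non-archimedean.
\item[(ii)] Each fiber of $c_i$ is a finite union of $H(F)$-orbits, each of which is open in the fiber.
\item[(iii)] For each $x$, the map $H(F)/H_x(F)\to H(F)\cdot x$ is a homeomorphism.
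\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gr(E_j)$ be the variety of subspaces of $E_j$ of all dimensions, and put
$$Y:=\prod_j\Gr(E_j)(F).$$
This space satisfies (i). For $x\in X(F)$ the set $O_x$ is Galois-stable, so the subspace $I_j(x)$ is defined over $F$. We obtain an $H(F)$-invariant map
$$c:X(F)\to Y,\qquad c(x)=(I_j(x))_j.$$
Let $\rho_j(x)$ be the codimension of $I_j(x)$ in $E_j\otimes\oF$. Put
$$T_i:=\Big\{x\ :\ \sum_j\rho_j(x)\le i\Big\},$$
and let $c_i$ be the restriction of $c$.

\medskip

Fix $x$ and $j$. Choose $h_1,\dots,h_{\rho_j(x)}\in H(\oF)$ such that the points $h_kx$ lie in $X_j$ and the evaluations at these points are linearly independent on $E_j\otimes\oF$. The $h_k$ are defined over a finite extension $F'$ of $F$.

For $x'\in X(F)$ near $x$, the points $h_kx'$ lie in $X_j(F')$. The evaluations at them depend continuously on $x'$ and remain independent. They vanish on $I_j(x')$. Hence
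$$\rho_j(x')\ge\rho_j(x),$$
and in the case of equality $I_j(x')$ is their common kernel.

It follows that $T_i$ is closed, and that each $\rho_j$ is locally constant on $T_i\setminus T_{i-1}$. On this set $I_j$ is continuous as a map to $\Gr(E_j)(F')$, and hence as a map to the subspace $\Gr(E_j)(F)$.

\medskip

If $c(x)=c(x')$, then $O_x$ and $O_{x'}$ have the same closure, by the definition of a test system. Each orbit is open and dense in its closure, so $O_x=O_{x'}$. The converse is clear. Thus the fiber of $c_i$ through $x$ is the set of $F$-points of the orbit variety of $x$.

This set is a finite union of $H(F)$-orbits, by the finiteness of Galois cohomology over $F$ \cite{BS}. In characteristic $0$ the orbit maps are smooth, hence open on $F$-points. This gives (ii) and (iii).
\end{proof}

\ssec{D\'evissage}

\sssec{}\label{sss:setup}
Let $\Gamma$ be a finite cover of $H(F)$. It acts on $X(F)$. Suppose that we are given:
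\begin{itemize}
\item a decomposition $\Gamma=\Lambda\ltimes U$ as a topological semidirect product, where $U$ may be trivial;
\item an action of $\Lambda$ on a $C^*$-algebra $B$, all of whose primitive ideals are closed points of $\Prim B$;
\item a $\Lambda$-equivariant homeomorphism $X(F)/U\simeq\Prim B$, written $x\mapsto P_x$.
\end{itemize}
Let $\Lambda_{[x]}\subset\Lambda$ be the stabilizer of $P_x$. It is a closed subgroup. The stabilizer of $U\cdot x$ in $\Gamma$ is $\Gamma_xU$, and it contains $U$. Therefore
\begin{equation}\label{e:stab}
\Gamma_xU=\Lambda_{[x]}\ltimes U.
\end{equation}
Put $D_x:=(B/P_x)\rtimes\Lambda_{[x]}$.

\begin{prop}\label{p:dev}
If the action has a test system of size $M$, then
$$\nu(B\rtimes\Lambda)\le(M+1)(2M^2+1)\cdot\sup_x\nu(D_x).$$
If $F$ is non-archimedean, then also $\tau(B\rtimes\Lambda)\le\sup_x\tau(D_x)$.
\end{prop}

\begin{proof}
The projection $X(F)\to X(F)/U$ is open, and the sets $T_i$ of Proposition~\ref{p:strat} are $U$-stable. So the $T_i/U$ are closed $\Lambda$-stable subsets of $\Prim B$. The maps $c_i$ descend to continuous $\Lambda$-invariant maps on the successive differences.

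By (C1) and (C2), the algebra $B\rtimes\Lambda$ has a filtration of length $M+1$ whose subquotients are $C(Y)$-algebras. By Proposition~\ref{p:strat}(ii), each fiber of these is a finite direct sum of algebras $A_{\Omega/U}$, where $\Omega=\Gamma\cdot x$ is a single orbit.

By Proposition~\ref{p:strat}(iii) and \eqref{e:stab}, there are homeomorphisms
$$\Omega/U\simeq\Gamma/\Gamma_xU\simeq\Lambda/\Lambda_{[x]}.$$
So (C3) shows that $A_{\Omega/U}$ is Morita equivalent to $D_x$.

The first inequality now follows from (N1)--(N3) and \eqref{e:bundle}. The second follows from Lemma~\ref{l:tau}, since $\dim Y=0$.
\end{proof}

\section{The reductive case}\label{s:red}

\ssec{Statement of the result}

\begin{prop}\label{p:red}
Let $L\subset\GL_n$ be reductive, and let $\Lambda$ be a finite cover of $L(F)$.

{\em(a)} If $F$ is non-archimedean, then $\dn(C^*(\Lambda))$ and $\tau(C^*(\Lambda))$ are at most $\rk(L)$.

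{\em(b)} If $F$ is archimedean, then $\dn(C^*(\Lambda))\le4n$.
\end{prop}

In both cases, $\nu(C^*(\Lambda))\le4n+1$.

\ssec{Proof in the non-archimedean case}

Put $r=\rk(L)$. Let $\Lambda_0\subset\Lambda$ be the preimage of $L^0(F)$, an open normal subgroup of finite index. We write $\CH(-)$ for the convolution algebra of locally constant, compactly supported functions. For a compact open subgroup $K$, let $e_K$ be the corresponding projection.

\sssec{}\label{sss:bern}
We use Bernstein's theory of the center \cite{BD}. See \cite{FP} for an account that includes finite covers.

The Bernstein center $\fz$ of $\Lambda_0$ consists of the conjugation-invariant distributions $z$ on $\Lambda_0$ such that $z*\CH(\Lambda_0)\subset\CH(\Lambda_0)$. It is a product $\prod_s\fz_s$ of finitely generated domains, each of Krull dimension $\le r$.

For compact open subgroups $K,K'\subset\Lambda_0$, the action of $\fz$ on $e_K\CH(\Lambda_0)$ factors through a finite product of the $\fz_s$. Moreover, $e_K\CH(\Lambda_0)e_{K'}$ is a finitely generated $\fz$-module.

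\begin{lem}\label{l:center}
Let $K\subset\Lambda_0$ be compact open, and put $\CH_K:=e_K\CH(\Lambda)e_K$. The center $Z$ of $\CH_K$ is a finitely generated algebra of Krull dimension $\le r$, and $\CH_K$ is a finitely generated $Z$-module.
\end{lem}

\begin{proof}
The finite group $\Lambda/\Lambda_0$ acts on $\fz$ by conjugation and permutes its factors. Choose a finite stable set $\Sigma$ of factors such that $\fz$ acts on $e_K\CH(\Lambda_0)$ through $\fz_\Sigma:=\prod_{s\in\Sigma}\fz_s$. The algebra of invariants $\fz_\Sigma^\Lambda$ is finitely generated of dimension $\le r$, and $\fz_\Sigma$ is finite over it.

An element of $\fz_\Sigma^\Lambda$, extended by zero, is a conjugation-invariant distribution on $\Lambda$. Hence $z\mapsto z*e_K$ is a homomorphism $\fz_\Sigma^\Lambda\to Z$.

If $g$ runs over representatives of $\Lambda/\Lambda_0$, then
$$\CH_K=\bigoplus_g\ e_K\,\CH(\Lambda_0)\,e_{gKg^{-1}}*\delta_g.$$
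By Sect.~\ref{sss:bern}, $\CH_K$ is finite over $\fz_\Sigma^\Lambda$. So is its submodule $Z$, and the lemma follows.
\end{proof}

\sssec{}
The algebra $\CH_K$ is a dense $*$-subalgebra of the unital corner
$$B_K:=e_KC^*(\Lambda)e_K.$$
Its center $Z$ is stable under the involution. The closure of $Z$ is a central unital subalgebra $C(Y_K)\subset B_K$.

The self-adjoint part of $Z$ is a finitely generated real algebra of Krull dimension $\le r$. Restriction of characters embeds $Y_K$ in its set of real points. Hence $\dim Y_K\le r$.

For $y\in Y_K$, let $\mathfrak m_y\subset Z$ be the corresponding maximal ideal. The finite-dimensional algebra $\CH_K/\mathfrak m_y\CH_K$ has dense image in the fiber $(B_K)_y$, so this fiber is finite-dimensional. By \eqref{e:bundle} and Lemma~\ref{l:tau}(b),
$$\dn(B_K)\le r\qquad\text{and}\qquad\tau(B_K)\le r.$$

\sssec{}
Let $K$ run through a decreasing basis of neighborhoods of the identity. The corners $B_K$ increase and have dense union, so (N2) gives $\dn(C^*(\Lambda))\le r$.

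The spaces $\Prim B_K$ form an increasing open cover of $\Prim C^*(\Lambda)$. Every compact subset lies in one of them, so $\tau(C^*(\Lambda))\le r$. \qed

\ssec{Proof in the archimedean case}

\sssec{}
Here $\Lambda$ is a real Lie group with finitely many components. Its identity component $\Lambda^0$ is a finite cover of a connected linear reductive group.

By theorems of Harish-Chandra \cite[Chs.~3 and 5]{Wa}, the irreducible unitary representations of $\Lambda^0$ are admissible, so $\Lambda^0$ is CCR. Moreover, only finitely many of them have a given infinitesimal character.

Let $\fz$ now denote the algebra of $\Lambda$-invariants in the complexified enveloping algebra. It is the ring of invariants of the finite group $\Lambda/\Lambda^0$ in the center of that algebra. So it is finitely generated, of Krull dimension $\le2n$. Its space $Y$ of complex points has covering dimension $\le4n$.

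\sssec{}
An irreducible unitary representation $\pi$ of $\Lambda$ restricts to a finite sum of $\Lambda$-conjugate irreducible representations of $\Lambda^0$. Hence $\Lambda$ is CCR, and $\fz$ acts on the smooth vectors of $\pi$ by a character $\chi_\pi\in Y$. By Harish-Chandra's finiteness theorem and Frobenius reciprocity, the map $\pi\mapsto\chi_\pi$ has finite fibers.

This map is continuous. Indeed, let $\omega$ be a pure state attached to $\pi$. For $z\in\fz$ and $\varphi\in C_c^\infty(\Lambda)$ with $\omega(\varphi)\ne0$, we have
$$\chi_\pi(z)=\omega(z*\varphi)/\omega(\varphi).$$
So $\chi_\pi$ is a continuous function of $\omega$. The map from pure states to the unitary dual is an open surjection \cite[3.4.11]{Di}, and continuity follows.

\sssec{}
Thus $C^*(\Lambda)$ is a $C_0(Y)$-algebra whose fibers are CCR algebras with finite spectrum. Such an algebra is a finite direct sum of algebras $\CK$, so it has nuclear dimension $0$. Now apply \eqref{e:bundle}. \qed

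\section{Proof of the main theorem}\label{s:proof}

\ssec{Reduction to a key lemma}

The following statement contains Theorem~\ref{i:main}, since we may always increase $\delta$.

\begin{thm}\label{t:main}
Let $H\subset\GL_n$ have complexity $\le\delta$, where $\delta\ge n$. Put
$$M=M(n,\delta),\qquad N=(M+1)(2M^2+1).$$
For every finite cover $\Gamma$ of $H(F)$,
$$\nu(C^*(\Gamma))\le(4n+1)\,N^{\dim H}.$$
If $F$ is non-archimedean, then $\tau(C^*(\Gamma))\le\rk(H)$.
\end{thm}

\begin{lem}\label{l:key}
In the situation of the theorem, there is a family of algebraic subgroups $H_\alpha\subset H$, and of finite covers $\Gamma_\alpha$ of $H_\alpha(F)$, with the following properties.
\begin{enumerate}
\item[(i)] For each $\alpha$, either $H_\alpha$ is reductive, or $H_\alpha$ has complexity $\le\delta$ and $\dim H_\alpha<\dim H$.
\item[(ii)] $\nu(C^*(\Gamma))\le N\cdot\sup_\alpha\nu(C^*(\Gamma_\alpha))$.
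\item[(iii)] If $F$ is non-archimedean, then $\tau(C^*(\Gamma))\le\sup_\alpha\tau(C^*(\Gamma_\alpha))$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming the lemma]
We use induction on $\dim H$, with $n$ and $\delta$ fixed. If $\dim H=0$, then $\Gamma$ is finite and there is nothing to prove.

Otherwise, apply Proposition~\ref{p:red} to the reductive $H_\alpha$ and the induction hypothesis to the others. In both cases
$$\nu(C^*(\Gamma_\alpha))\le(4n+1)\,N^{\dim H-1}.$$
For non-archimedean $F$ we also get $\tau(C^*(\Gamma_\alpha))\le\rk(H_\alpha)\le\rk(H)$. The theorem follows from (ii) and (iii).
\end{proof}

\ssec{Recollections: the orbit method}

Let $R$ be a unipotent group over $F$. Put $U=R(F)$ and $\fu=\operatorname{Lie}(R)$, and fix a nontrivial unitary character of $F$. We use three known facts.

\sssec{}\label{sss:split}
Every finite cover of $U$ has a unique splitting by a continuous homomorphism; see \cite[Ch.~II]{Du} or \cite[Appendix~I]{MW}.

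\sssec{}\label{sss:kir}
The group $U$ is CCR. Kirillov's construction $f\mapsto\pi_f$ gives a bijection
$$\fu^*/U\to\widehat U=\Prim C^*(U),$$
which is equivariant for the automorphisms of $R$ \cite{Ki,Mo}. This bijection is a homeomorphism, by \cite{Br} in the archimedean case and by \cite{BoS} in the $p$-adic case.

\sssec{}\label{sss:weil}
For $f\in\fu^*$, the form $f([-,-])$ is symplectic on the quotient $\fu/\fu_f$ by its radical. Let $Q$ be an algebraic group that acts on $R$ by automorphisms and fixes $f$. Let $\widetilde Q$ be the pullback to $Q(F)$ of the metaplectic double cover of $\mathrm{Sp}(\fu/\fu_f)$.

Then there is a continuous unitary representation $S$ of $\widetilde Q$ on the space of $\pi_f$ such that
$$S(g)\,\pi_f(u)\,S(g)^{-1}=\pi_f(g\cdot u),\qquad g\in\widetilde Q,\ u\in U.$$
See \cite[Ch.~II]{Du}, and also \cite{LP} for the $p$-adic case.

\ssec{Proof of Lemma~\ref{l:key}}

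\sssec{}
Let $R$ be the unipotent radical of $H$. Choose a Levi decomposition $H=L\ltimes R$ over $F$ \cite{Mos}, and let $\Lambda\subset\Gamma$ be the preimage of $L(F)$.

By Sect.~\ref{sss:split}, the group $U=R(F)$ lifts to a closed subgroup of $\Gamma$. The lift is normal because it is unique. Thus
$$\Gamma=\Lambda\ltimes U\qquad\text{and}\qquad C^*(\Gamma)\simeq C^*(U)\rtimes\Lambda.$$

By Sect.~\ref{sss:kir}, we are in the situation of Sect.~\ref{sss:setup}, with $X=\fu^*$ and $B=C^*(U)$. For $f\in\fu^*$ we have $B/P_f\simeq\CK$, the compact operators on the space of $\pi_f$. Lemma~\ref{l:test}(b) and Proposition~\ref{p:dev} give
$$\nu(C^*(\Gamma))\le N\cdot\sup_f\nu(D_f),\qquad D_f=\CK\rtimes\Lambda_{[f]}.$$
For non-archimedean $F$ they also give $\tau(C^*(\Gamma))\le\sup_f\tau(D_f)$.

It therefore suffices to show that each $D_f$ is a quotient of $\CK\otimes C^*(\Gamma_\alpha)$, for some pair $(H_\alpha,\Gamma_\alpha)$ as in (i). There are two cases.

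\sssec{The case $\dim H_f=\dim H$}
Here $H_f$ contains $H^0$, and hence $R$. So $f$ vanishes on $[\fu,\fu]$, its $U$-orbit is a point, and $\pi_f$ is a character.

Consequently $\Lambda_{[f]}$ is the preimage of $(L\cap H_f)(F)$, and $D_f=C^*(\Lambda_{[f]})$. The group $L\cap H_f$ contains $L^0$, so it is reductive. We take $H_\alpha=L\cap H_f$ and $\Gamma_\alpha=\Lambda_{[f]}$.

\sssec{The case $\dim H_f<\dim H$}
We take $H_\alpha=H_f$, which has complexity $\le\delta$ by Lemma~\ref{l:test}(b). Let $\Gamma_f\subset\Gamma$ be the preimage of $H_f(F)$. Apply Sect.~\ref{sss:weil} with $Q=H_f$, and put
$$\Gamma_\alpha:=\Gamma_f\times_{H_f(F)}\widetilde Q.$$
This is a finite cover of $H_f(F)$. It acts on $U$ through $\Gamma_f$.

By \eqref{e:stab}, multiplication in $\Gamma$ gives a continuous surjective homomorphism
$$\Gamma_\alpha\ltimes U\to\Gamma_fU=\Lambda_{[f]}\ltimes U,$$
which is the identity on $U$. It is open, because both groups are locally compact and second countable. It therefore induces a surjection
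$$C^*(U)\rtimes\Gamma_\alpha\to C^*(U)\rtimes\Lambda_{[f]},$$
compatible with the maps from $C^*(U)$ to the two multiplier algebras.

Divide both sides by the ideals generated by $P_f$. By (C1), we obtain a surjection
$$\CK\rtimes\Gamma_\alpha\to D_f.$$
The action of $\Gamma_\alpha$ on $\CK$ is conjugation by the unitary representation $S$. Hence
$$\CK\rtimes\Gamma_\alpha\simeq\CK\otimes C^*(\Gamma_\alpha).$$
This proves the lemma, and with it Theorem~\ref{t:main}. \qed

\section{Implications}\label{s:cons}

\ssec{Proof of Theorem~\ref{i:actions}}

Embed $G$ in some $\GL_n$. In Sect.~\ref{sss:setup}, take
$$\Gamma=\Lambda=G(F),\qquad U=1,\qquad B=C_0(X(F)).$$
Then $D_x=C^*(G_x(F))$.

By Lemma~\ref{l:test}(a), the action has a test system, and the groups $G_x$ have bounded complexity. By Theorem~\ref{t:main}, the numbers $\nu(D_x)$ are bounded, and $\tau(D_x)\le\rk(G_x)$ if $F$ is non-archimedean. Proposition~\ref{p:dev} now gives both assertions. \qed

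\ssec{Proof of Theorem~\ref{i:rank}}

The upper bounds are Theorem~\ref{t:main} and Proposition~\ref{p:red}(a). It remains to show that both dimensions are at least $r=\rk(G)$.

\sssec{}
Let $L$ be a Levi factor of $G$. Then $\rk(L)=r$, and $C^*(L(F))$ is a quotient of $C^*(G(F))$. So we may assume that $G=L$.

Let $K\subset L(F)$ be a special maximal compact subgroup. By the Satake isomorphism \cite[Sect.~4]{Car}, the algebra $\CH_K$ is commutative. Hence so is the corner $B_K$.

\sssec{}
The unitary unramified characters of a minimal Levi subgroup form a compact torus of dimension $r$. Each of them gives a unitary principal series representation with a one-dimensional space of $K$-fixed vectors, and hence a character of $B_K$.

Again by the Satake isomorphism, this map from the torus to $\Prim B_K$ is continuous, and its fibers are the orbits of the finite Weyl group. It is therefore injective on some small $r$-cube. So $\Prim B_K$ contains an $r$-cube.

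The space $\Prim B_K$ is open in $\Prim C^*(L(F))$, which gives the bound for $\tau$. The bound for $\dn$ follows from (N1) and (N4). \qed

\begin{rem}
Nuclear dimension cannot be replaced by decomposition rank in Theorem~\ref{i:main}. For the affine group of a $p$-adic field, the group algebra is $C_0(F)\rtimes F^\times$. Let $\mathcal O\subset F$ be the ring of integers. A uniformizer conjugates the projection $1_{\mathcal O}\,e_{\mathcal O^\times}$ to a proper subprojection. So the algebra is not stably finite, and its decomposition rank is infinite.
\end{rem}

\ssec{Stability}

Robert \cite{Ro} proved that a $\sigma$-unital $C^*$-algebra of finite nuclear dimension is stable if it has no nonzero unital quotients and no nonzero bounded traces. Combined with Theorem~\ref{i:main}, this gives the following.

\begin{cor}
Let $G$ be a linear algebraic group over $F$. Let $J\subset C^*(G(F))$ be the common kernel of all finite-dimensional unitary representations. Then $J$ is stable.
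\end{cor}

\begin{proof}
The ideal $J$ has finite nuclear dimension by Theorem~\ref{i:main}, and it is of type I by \cite{BE}. It has no finite-dimensional irreducible representations, since such a representation would extend to $C^*(G(F))$ and would then vanish on $J$.

A nonzero unital quotient of $J$ would have a simple unital quotient of type I, that is, a matrix algebra. A nonzero bounded trace would give an extremal one, and hence a nonzero representation generating a finite factor of type I. This is again a matrix algebra. Both are impossible, so Robert's theorem applies.
\end{proof}

\end{document}
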